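# Large deviations for the single ring theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petz and Réffy proved a large deviation principle for the eigenvalues of a truncated Haar unitary matrix, that is, of $UT$ with $T$ a projection. We prove such a principle for arbitrary deterministic $T$, which may be singular or unbounded, and for products $U_1T_1\cdots U_kT_k$. The rate function depends on the limiting singular value distributions and on one further number, the exponential order of the determinant. Its unique zero is the Brown measure of the limiting R-diagonal operator. We also obtain the large deviation principle for the Feinberg–Zee matrix model.

## 1. Introduction and results

Throughout, "LDP" means a large deviation principle at speed $N^2$ with a good rate function. The space $\mathcal P(\mathbb C)$ of probability measures has the weak topology, and $\mathbb C^*=\mathbb C\setminus\{0\}$.

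### Previous results

Petz and Réffy [PR] considered the $n\times n$ corner of an $N\times N$ Haar unitary matrix, with $N/n\to\lambda\in(1,\infty)$. They showed that its empirical eigenvalue distribution has large deviations at speed $n^2$, with rate function
$$-\iint\log|z-w|\,d\mu\, d\mu-(\lambda-1)\int\log(1-|z|^2)\,d\mu+B_\lambda . \tag{1}$$
They observed that the minimizer agrees with a Brown measure, and proposed studying this relation.

Later work on truncations gave limit laws in other regimes [DJL] and for products [AB], as well as concentration and rigidity [MS]. The principle (1), like those for Ginibre and Haar matrices [BZ, HP], is a Coulomb gas result, and there are now general LDPs for such gases [CGZ, Ga]. They apply when the eigenvalue density has the form $\prod_{i<j}|z_i-z_j|^2\prod_i w_N(z_i)$. The eigenvalues of $UT$ do not in general have such a density.

For general $T$, the limit law is the single ring theorem, predicted by Feinberg and Zee [FZ] and proved by Guionnet, Krishnapur and Zeitouni [GKZ]. Its hypotheses were weakened in [RV, BD], and a local law was proved in [BES]. Ho and Zhong [HZ] obtained convergence in probability for uniformly bounded $T$ with no regularity assumption. To my knowledge, no LDP was known for general $T$, or for the Feinberg–Zee model with a general potential.

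### The model

Fix $k\ge1$ and let
$$X_N=U_1T_1U_2T_2\cdots U_kT_k .$$
Here the $U_\alpha$ are independent $N\times N$ Haar unitary matrices and the $T_\alpha=T_{\alpha,N}$ are deterministic. Let $L_N$ be the empirical eigenvalue distribution of $X_N$, and $\nu_{\alpha,N}$ that of $T_\alpha^*T_\alpha$.

Let $\mathcal P_{\log}$ be the space of probability measures on $[0,\infty)$ with $\int\log^+s\,d\nu<\infty$. Convergence in $\mathcal P_{\log}$ means weak convergence together with convergence of this integral. For uniformly bounded matrices it is just weak convergence. We assume:

**(H1)** $\nu_{\alpha,N}\to\nu_\alpha$ in $\mathcal P_{\log}$ for each $\alpha$, and $p:=\min_\alpha\nu_\alpha((0,\infty))>0$.

**(H2)** $\kappa_N:=N^{-1}\log|\det(T_1\cdots T_k)|^2\to\kappa\in[-\infty,\infty)$.

Given (H1), condition (H2) always holds along a subsequence, and it holds with $\kappa=-\infty$ if $p<1$.

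### The rate function

For $\mu\in\mathcal P(\mathbb C)$, define the *angular energy*
$$A(\mu)=\iint_{\mathbb C^*\times\mathbb C^*}\log\frac{\max(|z|,|w|)}{|z-w|}\,d\mu(z)\,d\mu(w).$$
The integrand is at least $-\log2$. Let $f_\mu:(0,1)\to[-\infty,\infty)$ be the nonincreasing function whose law under Lebesgue measure is the law of $\log|z|^2$ under $\mu$. When $f_\mu^+$ is integrable, put $S_\mu(t)=\int_0^tf_\mu$.

For $x\in\mathbb R^N$, similarly put $f_x(t)=x_{\lceil Nt\rceil}$ and $S_x(t)=\int_0^tf_x$. With $V$ Haar unitary, let
$$H_N(a,c)=N^{-2}\log\mathbb E\exp\big(N\operatorname{Tr}(\operatorname{diag}(c)\,V^*\operatorname{diag}(a)V)\big).$$
We use the theorem of Guionnet and Zeitouni [GZ]: if $a^N,c^N$ are uniformly bounded and $f_{a^N}\to a$, $f_{c^N}\to c$ in $L^1$, then $H_N(a^N,c^N)$ converges to a limit $H(a,c)$ depending only on $a$ and $c$. See [MM] for a statement in this generality, for Matytsin's variational formula for $H$, and for a numerical method.

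Let $\Theta_p$ be the set of finite signed measures $\theta$ with compact support in $[0,p)$ such that $\theta+\mathrm{Leb}\ge0$. For such $\theta$, the function
$$c_\theta(t)=1-t+\theta((t,1])$$
is bounded and nonincreasing. Write $s^\varepsilon=\varepsilon+\min(s,1/\varepsilon)$, and let $\nu^\varepsilon$ be the image of $\nu$ under this map. Let $a_\nu^\varepsilon$ be the nonincreasing function on $(0,1)$ with the law of $\log s$ under $\nu^\varepsilon$. Define
$$\Lambda^\varepsilon_\nu(\theta)=H(a_\nu^\varepsilon,c_\theta)-H(a_\nu^\varepsilon,c_0),\qquad \Lambda_\nu(\theta)=\lim_{\varepsilon\downarrow0}\Lambda_\nu^\varepsilon(\theta).$$
Proposition 7 shows that this limit exists and is finite when $\nu((0,\infty))\ge p$.

Call $\mu$ *admissible* if
$$\int\log^+|z|\,d\mu<\infty,\qquad\mu(\mathbb C^*)=p,\qquad\int\log|z|^2\,d\mu\ge\kappa .$$
For admissible $\mu$, set
$$J(\mu)=\sup_{\theta\in\Theta_p}\Big\{\int S_\mu\,d\theta-\sum_{\alpha=1}^k\Lambda_{\nu_\alpha}(\theta)\Big\}.$$
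Otherwise set $J(\mu)=\infty$. Taking $\theta=0$ shows that $J\ge0$.

### New results

**Theorem 1.** *Under (H1) and (H2), $L_N$ satisfies the LDP in $\mathcal P(\mathbb C)$ with rate function $I=A+J$.*

Taking $k=1$ and $T_1$ a projection recovers (1), including its constant (Section 9). That section also shows that (H2) cannot be dropped: changing a single singular value can change the rate function.

For $0<t<\nu((0,\infty))$, let $\xi_\nu(t)>0$ solve $\int\frac{\xi s}{1+\xi s}\,d\nu(s)=t$. Voiculescu's S-transform is given by $\mathcal S_\nu(-t)=\frac{1-t}{t}\,\xi_\nu(t)$.

**Theorem 2.** *The function $I$ has exactly one zero $\mu_*$. It is rotation invariant, $\mu_*(\{0\})=1-p$, and*
$$e^{f_{\mu_*}(t)}=\prod_{\alpha=1}^k\mathcal S_{\nu_\alpha}(-t)^{-1},\qquad0<t<p. \tag{2}$$
*Under (H1) alone, for every neighbourhood $G$ of $\mu_*$ there is $c>0$ such that $\mathbb P(L_N\notin G)\le e^{-cN^2}$ for all large $N$. In particular $L_N\to\mu_*$ almost surely.*

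Formula (2) is the Haagerup–Larsen formula for the Brown measure of a product of free R-diagonal operators ([HL], and [HS] in the unbounded case). So the coincidence noticed in [PR] holds in general. Theorem 2 also proves the single ring theorem for unbounded $T$, with an $e^{-cN^2}$ bound and without Hermitization.

Finally, let $\mathcal V:[0,\infty)\to\mathbb R$ be continuous with $\mathcal V(s)/\log s\to\infty$. Let $\mathcal E(\nu)$ be $\int\mathcal V\,d\nu-\iint\log|s-s'|\,d\nu\,d\nu$ minus its minimum. Write $I_\nu$ for the rate function of Theorem 1 with $k=1$, $\nu_1=\nu$ and $\kappa=-\infty$.

**Theorem 3.** *If the complex $N\times N$ matrix $X$ has density proportional to $\exp(-N\operatorname{Tr}\mathcal V(X^*X))$, then its empirical eigenvalue distribution satisfies the LDP with rate function*
$$\mu\mapsto\inf_{\nu:\ \mathcal E(\nu)<\infty}\{\mathcal E(\nu)+I_\nu(\mu)\}.$$

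### Method and credit

We start from the exact relation between eigenvalues and singular values found by Kieburg and Kösters [KK], rewritten so that the logarithms of the radii carry a log-concave weight. For one matrix $T$ with $T$ and $T^{-1}$ uniformly bounded, this weight is a tilt of the law of the diagonal of a randomly rotated bounded Hermitian matrix. The LDP for that diagonal is due to Belinschi, Guionnet and Huang [BGH], and the form of $J$ is modelled on their rate function.

Their theorem does not reach singular $T$, so it does not cover projections, and we do not use it. Our lower bound uses log-concavity, a tool also used for large deviations of hives in [NS]. Small singular values are controlled by a monotonicity argument for Gelfand–Tsetlin patterns (Lemma 6). Orthogonal and symplectic matrices are not treated.

## 2. Cited tools and a reduction

For a positive definite matrix $M$, let $M_l$ be its leading $l\times l$ block. Put $D_l(M)=\det M_l$ and $D_0=1$. The *pivots* are $r_l(M)=D_l/D_{l-1}$. They are the squared diagonal entries of the Cholesky factor. They increase with $M$, because
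$$r_l(M)=\min\{v^*Mv:\ v_l=1,\ v_i=0\text{ for }i>l\}.$$

Besides [GZ] and textbook facts, we use the following results.

**(T1)** [Ba, Prop. 4.7]. For $s_1>\dots>s_N$, let $\mathrm{GT}(s)$ be the polytope of arrays $(y^l_i)_{1\le i\le l<N}$ with $y_i^{l+1}\ge y^l_i\ge y^{l+1}_{i+1}$, where $y^N=s$. The eigenvalues of the leading blocks of $V^*\operatorname{diag}(s)V$ are uniformly distributed on $\mathrm{GT}(s)$.

**(T2)** Preston's inequality [Pr]. Suppose that probability densities on $\mathbb R^d$ satisfy $g(y\vee y')\,g'(y\wedge y')\ge g(y)\,g'(y')$ for all $y,y'$. Then $g$ stochastically dominates $g'$ in the coordinatewise order.

**(T3)** The logarithmic Sobolev inequality on $U(N)$ [Me], with Herbst's argument. If $\Phi$ is $\ell$-Lipschitz in the Hilbert–Schmidt norm, then $\log\mathbb Ee^{\Phi(V)}\le\mathbb E\Phi(V)+C\ell^2/N$.

**(T4)** [Bh, Thm. VIII.1.5]. The eigenvalues of two $N\times N$ matrices $X,X'$ can be matched within distance $4(\|X\|+\|X'\|)^{1-1/N}\|X-X'\|^{1/N}$.

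**(T5)** [Da]. If a sum of independent Bernoulli variables has an integer mean, then that mean is a mode.

**Reduction.** By (H1), $\|T_\alpha\|\le e^{CN}$. Move the singular values of each $T_\alpha$ by at most $e^{-N^3}$, so that they become distinct and at least $\frac12e^{-N^3}$. By (T4), the eigenvalues of $X_N$ move by $o(1)$, uniformly in the $U_\alpha$. This does not affect the LDP, and (H1) is preserved.

Condition (H2) is also preserved, with the same $\kappa$. Indeed, if all singular values exceed $e^{-N^2}$, then $\kappa_N$ changes by $o(1)$. Otherwise $\kappa_N\le-N$ both before and after the change, for large $N$.

We therefore assume that the eigenvalues $s_\alpha=(s_{\alpha,1}>\dots>s_{\alpha,N})$ of $T_\alpha^*T_\alpha$ satisfy
$$|\log s_{\alpha,i}|\le3N^3 . \tag{3}$$
Write $a_\alpha=\log s_\alpha\in\mathbb R^N$. All our arguments remain valid along subsequences of $N$.

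## 3. The law of the eigenvalues

Let $V_1,\dots,V_k$ be independent Haar unitary matrices, and consider the diagonal of $\sum_\alpha V_\alpha^*\operatorname{diag}(a_\alpha)V_\alpha$. By (T1), it is an affine image of a uniform point of $\prod_\alpha\mathrm{GT}(a_\alpha)$.

Let $\Pi$ be the relative interior of its range. This is a permutation invariant convex set of dimension $N-1$ in the hyperplane $\sum x_i=N\kappa_N$. Let $dx$ denote the uniform *probability* measure on $\Pi$, and let $h$ be the density of the diagonal with respect to $dx$.

By Brunn's concavity principle, $h^{1/d}$ is positive and concave on $\Pi$, where $d\le kN^2$ is the dimension of the fibres. Thus $h$ is continuous and log-concave. It is symmetric, because the diagonal is exchangeable.

Let $\Pi^\downarrow$ be the set of nonincreasing vectors in $\Pi$. Define the convex function
$$F_N(x)=-N^{-2}\log h(x)-\int_0^1S_x(t)\,dt+\text{const},$$
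with the constant chosen so that $e^{-N^2F_N}dx$ is a probability measure on $\Pi$. Note that $N^2\int_0^1S_x$ differs from $\sum_i(N-i)x_i$ by a constant on $\Pi$.

Under $\mathbb E_x$, let $\zeta_i=e^{x_i/2+\mathrm i\varphi_i}$ with independent uniform angles $\varphi_i$. Put
$$L(\zeta)=\frac1N\sum_i\delta_{\zeta_i},\qquad W(\zeta)=\prod_{i<j}|1-\zeta_j/\zeta_i|^2 .$$

**Proposition 4.**

(a) *The vector $x$ with $x_i=\sum_\alpha\log r_i(V_\alpha^*\operatorname{diag}(s_\alpha)V_\alpha)$ has law $e^{-N^2F_N(x)}dx$.*

(b) *For every Borel set $G\subset\mathcal P(\mathbb C)$,*
$$\mathbb P(L_N\in G)=\int_{\Pi^\downarrow}e^{-N^2F_N(x)}\;\mathbb E_x\big[W(\zeta)\,1_{L(\zeta)\in G}\big]\,dx. \tag{4}$$

*Proof.* (a) First let $k=1$. If $y$ is uniform on $\mathrm{GT}(s)$, then $g=\log y$ has density proportional to $\exp(\sum_{l<N}\sum_ig^l_i)$ on $\mathrm{GT}(\log s)$. The logarithmic pivots are $x_l=\sum_ig_i^l-\sum_ig_i^{l-1}$, so the exponent equals $\sum_i(N-i)x_i$. Under the uniform measure on $\mathrm{GT}(\log s)$, the same differences of row sums have density $h$, by (T1). This proves (a) for $k=1$. The general case follows because exponential tilting commutes with convolution.

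(b) Let $X$ be a bi-unitarily invariant random matrix whose law has compact support in $GL_N(\mathbb C)$. Let $z$ be its eigenvalues, and let $x_i=\log r_i(X^*X)$. We claim that, for every continuous symmetric function $\Phi$,
$$\mathbb E\,\Phi(z)=\frac1{N!}\,\mathbb E\,\mathbb E_x[\Phi(\zeta)W(\zeta)]. \tag{5}$$

Suppose first that $X$ has a density $g$. Put $\tilde g(z)=\int g(\operatorname{diag}(z)+Y)\,dY$, integrating over strictly upper triangular $Y$. By invariance, $\tilde g$ depends only on the moduli $|z_i|$.

The Jacobian of the Schur decomposition gives the eigenvalue density $C_N\prod_{i<j}|z_i-z_j|^2\,\tilde g(z)$. The Jacobian of the QR decomposition gives $\zeta$ the density $C_N'\prod_i|\zeta_i|^{2(N-i)}\,\tilde g(\zeta)$. The ratio of these densities is a constant multiple of $W$. So (5) holds with $1/N!$ replaced by some constant depending only on $N$.

For general $X$, multiply by an independent bi-invariant matrix that has a density and singular values in $[1-\delta,1+\delta]$, and let $\delta\to0$. Both sides are expectations of continuous functions on $GL_N(\mathbb C)$, so the identity persists. Taking $X$ Haar unitary and $\Phi=1$ identifies the constant, since $\mathbb E_0W=N!$.

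The eigenvalues of $X_N$ have the same law as those of $X=Y_1\cdots Y_k$, where $Y_\alpha=U_\alpha\operatorname{diag}(s_\alpha)^{1/2}V_\alpha$. Take successive QR decompositions $Y_k=Q_kR_k$ and $Y_\alpha Q_{\alpha+1}=Q_\alpha R_\alpha$. By invariance, the $R_\alpha$ are independent, and each is distributed as the triangular factor of $Y_\alpha$. Since $X=Q_1R_1\cdots R_k$, the vector $x$ in (5) has the law described in (a).

Finally, $e^{-N^2F_N}W$ is proportional to the symmetric function $h(x)\prod_{i<j}|\zeta_i-\zeta_j|^2$. Restricting the integral to $\Pi^\downarrow$ therefore cancels the factor $1/N!$. ∎

## 4. The angles

**Lemma 5.**

(a) *$A(\mu)\ge0$, and $A(\mu)=0$ only if $\mu$ is rotation invariant.*

(b) *If $\zeta^N\in(\mathbb C^*)^N$ have nonincreasing moduli and $L(\zeta^N)\to\mu$, then $\limsup N^{-2}\log W(\zeta^N)\le-A(\mu)$.*

(c) *If $x^N\in\mathbb R^N$ are nonincreasing, $f_{x^N}\to f_\mu$ a.e., and $G$ is an open neighbourhood of $\mu$, then*
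$$\liminf N^{-2}\log\mathbb E_{x^N}\big[W\,1_{L(\zeta)\in G}\big]\ge-A(\mu).$$

*Proof.* For $0<v\le1$, define a symmetric kernel by $\chi_v(z,w)=-\log|1-vw/z|$ when $0<|w|\le|z|$, and $\chi_v=0$ when $zw=0$. It is continuous away from $(0,0)$, with values in $(-\infty,\infty]$, and it is bounded if $v<1$. Also $A(\mu)=\iint\chi_1\,d\mu\,d\mu$. Since $|1-\omega|\le2|1-v\omega|$ for $|\omega|\le1$,
$$-\log2\le\chi_v\le\chi_1+\log2. \tag{6}$$
For a configuration with nonincreasing moduli,
$$\log W=-\sum_{i\ne j}\chi_1(\zeta_i,\zeta_j)\le2\log N!. \tag{7}$$
The inequality holds because every term in the expansion of the Vandermonde determinant has modulus at most $\prod_i|\zeta_i|^{N-i}$.

(a) Assume $A(\mu)<\infty$. Expanding the logarithm gives $\iint\chi_v\,d\mu\,d\mu=\sum_{m\ge1}v^m\beta_m/m$ for $v<1$, where
$$\begin{aligned}\beta_m&=\iint_{(\mathbb C^*)^2}e^{-m|\log|z/w||}\cos\big(m\arg(z/w)\big)\,d\mu\,d\mu\\&=\int_{\mathbb R}\Big|\int_{\mathbb C^*}|z|^{\mathrm i\eta}e^{\mathrm im\arg z}d\mu\Big|^2\frac{m\,d\eta}{\pi(m^2+\eta^2)}.\end{aligned}$$
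By (6) and dominated convergence, $A(\mu)=\sum_m\beta_m/m\ge0$. If $A(\mu)=0$, all nonzero angular Fourier modes of $\mu$ vanish, so $\mu$ is rotation invariant.

(b) Fix $K>0$, and $\varepsilon>0$ with $\mu(|z|=\varepsilon)=0$. By (7), applied to the points in the disc $|z|\le\varepsilon$, pairs of such points contribute at most $2\log N!$ to $\log W$. The function $\min(\chi_1,K)\,1_{\max(|z|,|w|)>\varepsilon}$ is bounded and $\mu\otimes\mu$-a.e. continuous. Hence
$$\limsup N^{-2}\log W\le-\iint\min(\chi_1,K)\,1_{\max(|z|,|w|)>\varepsilon}\,d\mu\,d\mu.$$
Let $K\to\infty$ and $\varepsilon\to0$, and apply Fatou's lemma.

(c) Assume $A(\mu)<\infty$. Choose any configurations whose empirical measures tend to $\mu$, order them by decreasing modulus, and replace the $i$th modulus by $e^{x^N_i/2}$. The old and new modulus profiles both tend a.e. to $e^{f_\mu/2}$. So the resulting configurations $\zeta^0$ still satisfy $L(\zeta^0)\to\mu$.

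Fix $u\in(0,1)$, and $\varepsilon$ as in (b). Under a new law $\mathbb Q$, let $\zeta_i=\zeta_i^0e^{\mathrm i\varphi_i}$ with independent angles chosen as follows. If $|\zeta_i^0|\le\varepsilon$, then $\varphi_i$ is uniform. Otherwise $\varphi_i$ has the Poisson kernel density, with Fourier coefficients $u^{|m|}$. The density of $\mathbb Q$ with respect to uniform angles is at most $(2/(1-u))^N$.

Under $\mathbb Q$, the measure $L(\zeta)$ converges in probability to a measure $\mu_{u,\varepsilon}$, and $\mu_{u,\varepsilon}\to\mu$ as $(u,\varepsilon)\to(1,0)$. For $(u,\varepsilon)$ close to $(1,0)$, the event $E=\{L(\zeta)\in G\}$ therefore has $\mathbb Q(E)\to1$.

Use the Fourier series of $\log|1-\omega e^{\mathrm i\varphi}|$, which converges in $L^2$ for $|\omega|\le1$. It shows that the $\mathbb Q$-mean of $\chi_1(\zeta_i,\zeta_j)$ is $\chi_{u^2}(\zeta_i^0,\zeta_j^0)$ if both moduli exceed $\varepsilon$, and is $0$ otherwise. Thus
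$$-N^{-2}\,\mathbb E_{\mathbb Q}\log W\to A_{u,\varepsilon}:=\iint_{|z|,|w|>\varepsilon}\chi_{u^2}\,d\mu\,d\mu.$$
The variable $Z=2\log N!-\log W$ is nonnegative by (7). Jensen's inequality, conditionally on $E$, gives
$$\mathbb E_{\mathbb Q}[W1_E]\ge\mathbb Q(E)\exp\big(-\mathbb E_{\mathbb Q}Z/\mathbb Q(E)\big)=e^{-N^2(A_{u,\varepsilon}+o(1))}.$$
Changing back to uniform angles costs a factor $e^{O(N)}$. Finally, $A_{u,\varepsilon}\to A(\mu)$ as $(u,\varepsilon)\to(1,0)$, by (6) and dominated convergence. ∎

## 5. Moments of principal minors

In this section there is one factor. Let $M=V^*\operatorname{diag}(s)V$ with $s_1>\dots>s_N>0$. We need negative moments of the minors, with no lower bound on the smallest $s_i$. The next lemma provides the required control.

**Lemma 6.** *Let $n+2\le m\le N$ and $s_m\ge\sigma>0$. Let $\psi=\prod_{l\le n}D_l^{\theta_l}$, where $\theta_l\ge-1$ and $\sum_l|\theta_l|\le BN$. Then*
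$$\frac{\mathbb E[\psi(M)\operatorname{Tr}M_n^{-1}]}{\mathbb E\,\psi(M)}\le\frac{(2+B)N}{\sigma}\exp\Big(\frac n{m-n-1}\Big).$$

*Proof.* **Step 1: a projection.** Let $\mathsf G$ be an $N\times n$ standard complex Gaussian matrix, with QR decomposition $\mathsf G=QR$. The isometry $Q$ is Haar distributed and independent of $R$. Let $P$ be the projection onto the first $m$ coordinates, and put
$$Y=Q^*PQ,\qquad Z=\mathsf G^*P\mathsf G=R^*YR.$$
Since $R$ is triangular,
$$\psi(Z)=\psi(Y)\,\psi(R^*R). \tag{8}$$
Write $\psi=\prod_{j\le n}r_j^{\lambda_j}$, where $\lambda_j=\sum_{l=j}^n\theta_l\in[-(n-j+1),BN]$.

By Bartlett's decomposition, the Cholesky factors of $Z$ and of $R^*R$ each have independent entries. The entries above the diagonal are standard complex Gaussians. The squared diagonal entries are Gamma variables, with shapes $m-j+1$ and $N-j+1$ respectively.

Let $\hat{\mathbb E}$ denote expectation after tilting by $\psi(Z)$. The tilt adds $\lambda_j$ to each of these shapes, and all the new shapes are at least $m-n\ge2$. In particular $\psi(Z)$ is integrable. By (8), $Y$ and $R$ remain independent, and the law of $Y$ is tilted by $\psi(Y)$.

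Let $u_j=\hat{\mathbb E}\operatorname{Tr}Z_j^{-1}$ and $u_0=0$. Inverting the Cholesky factor one column at a time gives
$$u_j=u_{j-1}+\frac{1+u_{j-1}}{m-j+\lambda_j}.$$
Hence $u_n\le\exp(n/(m-n-1))$.

The matrix $\hat{\mathbb E}RR^*$ is diagonal, with entries at most $(2+B)N$. Operator convexity of the inverse gives $\hat{\mathbb E}(RR^*)^{-1}\ge((2+B)N)^{-1}$. Since $\operatorname{Tr}Z^{-1}=\operatorname{Tr}(Y^{-1}(RR^*)^{-1})$, independence yields
$$\frac{\mathbb E[\psi(Y)\operatorname{Tr}Y^{-1}]}{\mathbb E\,\psi(Y)}\le(2+B)N\exp\Big(\frac n{m-n-1}\Big), \tag{9}$$
and both expectations are finite.

**Step 2: comparison.** Let $s^0=(\sigma,\dots,\sigma,0,\dots,0)$, with $m$ nonzero entries. For $0<u\le1$ put $s^u=(1-u)s^0+us$. This vector is positive and strictly decreasing, and $s^0\le s^u\le s$.

If $y\in\mathrm{GT}(s)$ and $y'\in\mathrm{GT}(s^u)$, then $y\vee y'\in\mathrm{GT}(s)$ and $y\wedge y'\in\mathrm{GT}(s^u)$. The weight $\psi=\prod_{l\le n}\prod_i(y_i^l)^{\theta_l}$ is a product over coordinates. So (T2) applies to the two tilted laws. Since $\operatorname{Tr}M_n^{-1}=\sum_i1/y^n_i$ is decreasing, the ratio in the lemma can only increase when $s$ is replaced by $s^u$.

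Let $u\downarrow0$. The leading $n\times n$ block then tends to $\sigma Y$, and is always at least $\sigma Y$. Because $\theta_l\ge-1$, both integrands are bounded by a constant independent of $u$ times
$$(1+\operatorname{Tr}Y^{-1})\prod_{l\le n}D_l(Y)^{-1}.$$
This is integrable, by Step 1 with all $\theta_l=-1$. Dominated convergence and (9) finish the proof. ∎

With $x_i=\log r_i(M)$, define
$$\Lambda_N(\theta;s)=N^{-2}\log\mathbb E\exp\Big(N^2\int S_x\,d\theta\Big).$$
Let $\Theta(\tau,B)$ be the set of signed measures on $[0,\tau]$ with $\theta+\mathrm{Leb}\ge0$ and total variation $\|\theta\|\le B$.

**Proposition 7.** *Suppose that the empirical measures $\nu_N$ of $s=s^N$ tend to $\nu$ in $\mathcal P_{\log}$, and let $0<\tau<\nu((0,\infty))$. Then $\Lambda_\nu$ is well defined and finite on $\Theta(\tau,B)$, and $\Lambda_N(\theta;s)\to\Lambda_\nu(\theta)$ uniformly there. Moreover, on this set,*
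$$|\Lambda_\nu(\theta)-\Lambda_\nu^\varepsilon(\theta)|\le\|\theta\|\,\rho(\varepsilon), \tag{10}$$
*where $\rho$ depends only on $\nu,\tau,B$, and $\rho(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* The function $S_x$ linearly interpolates the values $S_x(l/N)=N^{-1}\log D_l(M)$. Hence $\exp(N^2\int S_x\,d\theta)=\psi(M)$, with
$$n=\lceil\tau N\rceil,\qquad\theta_l=N\int(1-|Nt-l|)^+\,d\theta(t).$$
These exponents satisfy $\theta_l\ge-1$ and $\sum_l|\theta_l|\le N\|\theta\|$.

Choose $\sigma>0$ and $\tau'$ with $\tau<\tau'<\nu((\sigma,\infty))$, and let $m=\lfloor\tau'N\rfloor$. Then $s_m\ge\sigma$ for large $N$. By interlacing, $\operatorname{Tr}(M_l+u)^{-1}\le\operatorname{Tr}(M_n+u)^{-1}$ for $l\le n$ and $u\ge0$. Lemma 6, applied to $s+u$, therefore gives
$$\Big|\frac d{du}\Lambda_N(\theta;s+u)\Big|\le\frac{\|\theta\|}N\,\frac{\mathbb E[\psi(M+u)\operatorname{Tr}(M_n+u)^{-1}]}{\mathbb E\,\psi(M+u)}\le C\|\theta\|.$$

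Next lower $s+\varepsilon$ to $s^\varepsilon$. Every pivot decreases, so each $\log D_l$ drops by at most as much as $\log D_N$ does. That drop is at most $\sum_i\log^+(\varepsilon s_i)$. Combining the two steps,
$$|\Lambda_N(\theta;s)-\Lambda_N(\theta;s^\varepsilon)|\le\|\theta\|\Big(C\varepsilon+\int\log^+(\varepsilon s)\,d\nu_N(s)\Big). \tag{11}$$
As $N\to\infty$, the bracket tends to $\rho(\varepsilon):=C\varepsilon+\int\log^+(\varepsilon s)\,d\nu$, and $\rho(\varepsilon)\to0$ as $\varepsilon\to0$.

By Fubini's theorem,
$$\int S_x\,d\theta+\int_0^1S_x\,dt=\int_0^1f_xc_\theta\,dt. \tag{12}$$
Let $c_\theta^N$ be the vector of averages of $c_\theta$ over the $N$ intervals of length $1/N$. Proposition 4(a), extended to repeated eigenvalues by continuity, gives
$$\Lambda_N(\theta;s^\varepsilon)=H_N(\log s^\varepsilon,c^N_\theta)-H_N(\log s^\varepsilon,c_0^N).$$
By [GZ], this tends to $\Lambda_\nu^\varepsilon(\theta)$. The convergence is uniform on $\Theta(\tau,B)$. Indeed, the right side is Lipschitz in $c_\theta\in L^1$, uniformly in $N$, and uniformly bounded monotone functions form a precompact subset of $L^1$.

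Now (11) shows that $\Lambda_\nu^\varepsilon(\theta)$ is Cauchy as $\varepsilon\to0$, and all the assertions follow. ∎

## 6. The radii

We return to $k$ factors, and write $\Lambda=\sum_\alpha\Lambda_{\nu_\alpha}$.

**Lemma 8.** *For large $N$ and every $x\in\Pi^\downarrow$, there is a set $E(x)\subset\Pi^\downarrow$ of $dx$-measure at least $N^{-8N}$ whose points $y$ satisfy*
$$\|y-x\|_\infty\le N^{-3},\qquad F_N(y)\le F_N(x)+2N^{-2}.$$
*Moreover, for $\tau<p$ and uniformly in $\theta\in\Theta(\tau,B)$,*
$$\sup_{x\in\Pi^\downarrow}\Big\{\int S_x\,d\theta-F_N(x)\Big\}=\Lambda(\theta)+o(1). \tag{13}$$
*In particular, $\inf_{\Pi^\downarrow} F_N\to0$.*

*Proof.* Put $\eta=N^{-7}$. The set $(1-\eta)x+\eta\Pi$ has measure $\eta^{N-1}$. By (3), its points are within $N^{-3}$ of $x$. By concavity of $h^{1/d}$, on this set $h\ge(1-\eta)^dh(x)\ge h(x)/2$.

Let $E(x)$ consist of the decreasing rearrangements of these points. Rearranging preserves $h$, does not increase the distance to $x$, and loses at most a factor $N!$ in measure. This proves the first assertion.

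By Propositions 4(a) and 7,
$$N^{-2}\log\int_\Pi\exp\Big(N^2\Big[\int S_x\,d\theta-F_N(x)\Big]\Big)dx=\sum_\alpha\Lambda_N(\theta;s_\alpha)=\Lambda(\theta)+o(1).$$
By (12), the bracket equals $N^{-2}\log h(x)+\int f_xc_\theta$ plus a constant. Since $c_\theta$ is nonincreasing, decreasing rearrangement of $x$ does not decrease it. So the left side is at most the supremum in (13). Integrating over $E(x)$ gives the reverse inequality up to $o(1)$. ∎

**Proposition 9.** *Let $\mu\in\mathcal P(\mathbb C)$.*

(a) *If $x^N\in\Pi^\downarrow$ and $f_{x^N}\to f_\mu$ a.e., then $\liminf F_N(x^N)\ge J(\mu)$.*

(b) *If $J(\mu)<\infty$, there is such a sequence with $\limsup F_N(x^N)\le J(\mu)$.*

*Proof.* By Ky Fan's inequality, $S_x\le\bar S_N:=\sum_\alpha S_{a_\alpha}$ for $x\in\Pi$. By (H1), the functions $f_{a_\alpha}^+$ are uniformly integrable, and for some $\alpha$ we have $f_{a_\alpha}\to-\infty$ on $(p,1)$. So there is a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that
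$$S_x(t)\le\bar S_N(t)\le\omega(t)\ \text{ for all }t,\qquad\bar S_N(t)\to-\infty\ \text{ for }t>p. \tag{14}$$
For $x\in\Pi^\downarrow$, it follows that
$$\int_0^tf_x^+=\max_{u\le t}S_x(u)\le\omega(t),\qquad tf_x(t)\le\bar S_N(t). \tag{15}$$

(a) By (15), the functions $f_{x^N}^+$ are uniformly integrable. Hence $f_\mu^+$ is integrable, and Fatou's lemma gives $\limsup S_{x^N}(t)\le S_\mu(t)$ for all $t$. At $t=1$, this says $\kappa\le\int\log|z|^2\,d\mu$. By (14) and (15), we also have $p':=\mu(\mathbb C^*)\le p$.

Suppose $p'<p$. Take $\tau\in(p',p)$ and $\theta=-\mathrm{Leb}|_{[0,\tau]}$. Since $S_{x^N}(t)\to-\infty$ for $t>p'$, (13) gives
$$F_N(x^N)\ge-\int_0^\tau S_{x^N}-\Lambda(\theta)-o(1)\to\infty.$$

Suppose instead that $p'=p$, so that $\mu$ is admissible. For $\tau<p$, monotonicity bounds $f_{x^N}$ from below on $(0,\tau]$ for large $N$. Thus $f_{x^N}\to f_\mu$ in $L^1(0,\tau)$, and $S_{x^N}\to S_\mu$ uniformly on $[0,\tau]$. Now (13) gives $\liminf F_N(x^N)\ge\int S_\mu\,d\theta-\Lambda(\theta)$ for every $\theta\in\Theta_p$.

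(b) Write $S=S_\mu$ and $J=J(\mu)$. Fix $K\ge2$, and choose $\tau\in(0,p)$ with
$$(\omega(1)+K)(p-\tau)\le1/K.$$

*Step 1: a point whose partial sums are almost above $S$.* Let $\Gamma$ be the weakly compact convex set of positive measures on $[0,\tau]$ of mass at most $K$. For $\gamma\in\Gamma$, put $\theta_\gamma=\gamma-\mathrm{Leb}|_{[0,\tau]}\in\Theta(\tau,K+1)$. The function
$$\Phi(y,\gamma)=F_N(y)+\int(S-S_y)\,d\theta_\gamma$$
is continuous and convex in $y\in\Pi^\downarrow$, and continuous and affine in $\gamma$. By the minimax theorem and (13),
$$\inf_y\max_\gamma\Phi=\max_\gamma\inf_y\Phi\le J+o(1).$$

Choose $y=y^N$ attaining the left side up to $o(1)$, and let $\delta_N=\max_{[0,\tau]}(S-S_y)\ge0$. Then
$$\max_\gamma\Phi(y,\gamma)=F_N(y)+\int_0^\tau(S_y-S)+K\delta_N.$$
The negative part of $S_y-S$ is at most $\delta_N$ on $[0,\tau]$. Therefore
$$F_N(y)+\int_0^\tau(S_y-S)^++(K-1)\delta_N\le J+o(1). \tag{16}$$
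Since $F_N\ge-o(1)$, we get $\delta_N\le(J+1)/(K-1)$ for large $N$.

*Step 2: lowering the partial sums.* Put
$$S^K(t)=\int_0^t\big(\max(f_\mu,-K)+1/K\big).$$
This function is finite and concave on $[0,1]$, and $S^K\ge\max(S,-K)$. Admissibility gives $S^K(1)>\kappa$. Hence $S^K(1)>\kappa_N=S_y(1)$ for large $N$. Define $x\in\mathbb R^N$ by
$$S_x(l/N)=\min\big(S_y(l/N),S^K(l/N)\big),\qquad0\le l\le N.$$

A minimum of concave functions is concave, so $x$ is nonincreasing. Its partial sums are at most those of $y$, and its total is the same. By the majorization theorem, $x$ is a convex combination of permutations of $y$. Therefore $x\in\Pi^\downarrow$ and $h(x)\ge h(y)$, which gives
$$F_N(x)\le F_N(y)+\int_0^1(S_y-S_x).$$

The last integral is the trapezoidal sum for
$$(S_y-S^K)^+=\big(\max(S_y,-K)-S^K\big)^+.$$
This function has total variation bounded independently of $N$, since $\max(S_y,-K)$ is unimodal with values in $[-K,\omega(1)]$. So
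$$\int_0^1(S_y-S_x)=\int_0^1(S_y-S^K)^++o(1).$$

Split the integral on the right into three parts.

- On $[0,\tau]$, the integrand is at most $(S_y-S)^+$.
- The interval $[\tau,p]$ contributes at most $1/K$, by the choice of $\tau$.
- The interval $(p,1]$ contributes $o(1)$, by (14) and bounded convergence.

Together with (16), this gives, for all large $N$,
$$F_N(x)\le J+\frac2K,\qquad S_x\le S^K,\qquad S_x(l/N)\ge S(l/N)-\frac{J+1}{K-1}\quad\text{for }l/N\le\tau.$$

*Step 3: a diagonal sequence.* Let $K=K_N\to\infty$ slowly enough that these three bounds hold. Then $\tau\to p$, and $\limsup F_N(x^N)\le J$. Since $S^K\to S$ on $(0,p)$, we have $S_{x^N}\to S$ pointwise there. These functions are concave, so their derivatives converge a.e. Thus $f_{x^N}\to f_\mu$ a.e. on $(0,p)$. On $(p,1)$, (14) and (15) give $f_{x^N}\to-\infty=f_\mu$. ∎

## 7. Proof of Theorem 1

By (4) and (15), $L_N$ lies in the fixed compact set $\{\mu:\int\log^+|z|^2\,d\mu\le\omega(1)\}$. By [DZ, Thm. 4.1.11], it therefore suffices to show that, for every $\mu$,
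$$\lim_{\delta\to0}\limsup_NN^{-2}\log\mathbb P(L_N\in B_\delta)=\lim_{\delta\to0}\liminf_NN^{-2}\log\mathbb P(L_N\in B_\delta)=-I(\mu).$$
Here $B_\delta$ is the open ball of radius $\delta$ around $\mu$, in a metric for the weak topology. These identities also imply that $I$ is lower semicontinuous, with compact level sets.

**Upper bound.** By (4), $\mathbb P(L_N\in B_\delta)$ is at most the supremum of $e^{-N^2F_N(x)}W(\zeta)$ over $x\in\Pi^\downarrow$ and $\zeta$ with $|\zeta_i|^2=e^{x_i}$ and $L(\zeta)\in B_\delta$. If the upper bound failed, we could find such pairs along a subsequence with $L(\zeta^N)\to\mu$ and
$$\limsup\big(F_N(x^N)-N^{-2}\log W(\zeta^N)\big)<I(\mu).$$
Weak convergence implies a.e. convergence of quantile functions, so $f_{x^N}\to f_\mu$ a.e. This contradicts Lemma 5(b) and Proposition 9(a).

**Lower bound.** Suppose $I(\mu)<\infty$. Take $x^N$ from Proposition 9(b), and restrict the integral (4) to $E(x^N)$. Lemma 8 gives
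$$\mathbb P(L_N\in B_\delta)\ge N^{-8N}e^{-N^2F_N(x^N)-2}\inf_{y\in E(x^N)}\mathbb E_y\big[W\,1_{L(\zeta)\in B_\delta}\big].$$
Every sequence $y^N\in E(x^N)$ satisfies $f_{y^N}\to f_\mu$ a.e. By Lemma 5(c), the infimum is therefore at least $e^{-N^2(A(\mu)+o(1))}$. ∎

## 8. Proof of Theorem 2

The good rate function $I$ has at least one zero. Let $\mu$ be any zero. Then $A(\mu)=J(\mu)=0$. So $\mu$ is admissible, and it is rotation invariant by Lemma 5(a). It remains to determine $S_\mu$ on $(0,p)$.

For $0<t<\nu((0,\infty))$, put
$$S^*_\nu(t)=\inf_{\xi>0}\Big\{\int\log(1+\xi s)\,d\nu(s)-t\log\xi\Big\}+t\log t+(1-t)\log(1-t).$$
The expression in braces is convex and coercive in $\log\xi$, with minimizer $\xi_\nu(t)$. Consequently $S_\nu^*(t)$ is jointly continuous in $\nu\in\mathcal P_{\log}$ and $t$ on this domain, and
$$\frac d{dt}S_\nu^*(t)=-\log\xi_\nu(t)+\log\frac t{1-t}=-\log\mathcal S_\nu(-t). \tag{17}$$

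Consider one factor, with limit $\nu$. Fix $\varepsilon\in(0,1)$ and let $M=V^*\operatorname{diag}(s^\varepsilon)V$. All principal minors of size $l$ have the same mean. Hence $\mathbb ED_l(M)=e_l(s^\varepsilon)/\binom Nl$, where $e_l$ is the elementary symmetric polynomial.

The quantity $\xi^le_l(s^\varepsilon)/\prod_i(1+\xi s_i^\varepsilon)$ is the probability that a sum of $N$ independent Bernoulli variables equals $l$. It is always at most $1$. By (T5), it is at least $1/(N+1)$ when $\xi$ is chosen to make the mean equal to $l$. With Stirling's formula, we obtain
$$N^{-1}\log\mathbb ED_l(M)\to S^*_{\nu^\varepsilon}(t)\qquad\text{as }l/N\to t\in(0,1).$$

The spectrum of $M$ lies in $[\varepsilon,\varepsilon+1/\varepsilon]$, so $V\mapsto\log D_l(M)$ is $C_\varepsilon\sqrt N$-Lipschitz. By (T3) and Jensen's inequality, $\log\mathbb ED_l-\mathbb E\log D_l=O_\varepsilon(1)$. Thus the logarithmic pivots $x$ of $M$ satisfy $\mathbb ES_x(t)\to S^*_{\nu^\varepsilon}(t)$, boundedly in $t$.

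Take $\theta=\pm\mathrm{Leb}|_{[0,\tau]}$ with $\tau<p$, and let $0<u\le1$. Then $u\theta\in\Theta(\tau,1)$. The function $uN^2\int S_x\,d\theta$ is $C_\varepsilon uN^{3/2}$-Lipschitz in $V$, so (T3) gives
$$\Lambda_\nu^\varepsilon(u\theta)\le u\int S^*_{\nu^\varepsilon}\,d\theta+C'_\varepsilon u^2.$$
Since $J(\mu)=0$, this and (10) imply
$$\int S_\mu\,d\theta\le\frac1u\sum_\alpha\Lambda_{\nu_\alpha}(u\theta)\le\sum_\alpha\Big(\int S^*_{\nu_\alpha^\varepsilon}\,d\theta+C'_\varepsilon u+\rho_\alpha(\varepsilon)\Big).$$

Let $u\to0$ and then $\varepsilon\to0$. The convergence $S^*_{\nu^\varepsilon}\to S_\nu^*$ is bounded on $(0,\tau]$. Indeed, the infimum in the definition of $S^*_{\nu^\varepsilon}$ is concave in $t$, vanishes at $0$, converges at $\tau$, and is at most $\int\log(2+s)\,d\nu$. Using both signs of $\theta$, we get
$$\int_0^\tau S_\mu=\sum_\alpha\int_0^\tau S_{\nu_\alpha}^*\qquad\text{for all }\tau<p.$$
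Differentiating twice and using (17) gives (2). Hence the zero is unique, and it does not depend on $\kappa$.

Finally, assume only (H1), and let $G\ni\mu_*$ be open. Choose a subsequence along which $N^{-2}\log\mathbb P(L_N\notin G)$ tends to its upper limit and $\kappa_N$ converges. By Theorem 1, that upper limit is at most $-\inf_{G^c}I<0$. The Borel–Cantelli lemma gives almost sure convergence. ∎

## 9. Truncations and the role of the determinant

Let $k=1$ and $\nu=p\delta_1+(1-p)\delta_0$. By the limiting argument in Step 2 of Lemma 6, we may compute $\Lambda_\nu$ using exact projections of rank $m\sim pN$. By (8),
$$\mathbb E\psi(Y)=\prod_{j\le n}\frac{\Gamma(m-j+1+\lambda_j)\,\Gamma(N-j+1)}{\Gamma(m-j+1)\,\Gamma(N-j+1+\lambda_j)}.$$
Put $g(b)=b\log b-(b+1-p)\log(b+1-p)$. Stirling's formula gives
$$\Lambda_\nu(\theta)=\int_0^p\big[g(b(t))-g(p-t)\big]dt,\qquad b(t)=p-t+\theta((t,1]).$$
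Here $b$ ranges over the bounded nonincreasing functions on $(0,p)$ that equal $p-t$ near $p$. For admissible $\mu$, therefore,
$$J(\mu)=\sup_b\int_0^p\big[(b-p+t)f_\mu-g(b)+g(p-t)\big]dt.$$

The supremum can be taken pointwise over $b\ge0$. Indeed, the pointwise maximizer $b_*(t)\in[0,\infty]$ is nonincreasing in $t$. Use the test function equal to $\max(\min(b_*,K),p-\tau)$ on $(0,\tau)$ and to $p-t$ afterwards. For $K\ge1$ it lies between $p-t$ and $b_*$, so the integrand is nonnegative by concavity. Fatou's lemma applies as $K\to\infty$ and $\tau\uparrow p$.

We will also use the identity
$$\iint_{(\mathbb C^*)^2}\log\max(|z|,|w|)\,d\mu\,d\mu=\int_0^p(p-t)f_\mu(t)\,dt.$$

**The case $p<1$.** Here $\sup_{b\ge0}(bf-g(b))=(1-p)\log\frac{1-p}{1-e^f}$ for $f<0$, and the supremum is infinite for $f\ge0$. Put $\lambda=1/p$ and $\mu=(1-p)\delta_0+p\mu'$, with $\mu'$ carried by the unit disc. Then
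$$I(\mu)=p^2\Big[-\iint\log|z-w|\,d\mu'\,d\mu'-(\lambda-1)\int\log(1-|z|^2)\,d\mu'+B_\lambda\Big],$$
where
$$B_\lambda=\frac{p(1-p)\log(1-p)+\int_0^pg}{p^2}=-\frac{\lambda^2}2\log\lambda+\frac{\lambda^2-1}2\log(\lambda-1)+\frac{\lambda-1}2.$$
This is the rate function of [PR], with the same constant. The factor $p^2$ accounts for the change of speed.

**The case $p=1$.** Here $g=0$. So $I(\mu)=-\iint\log|z-w|\,d\mu\,d\mu$ if $\mu$ is carried by the closed unit disc and $\int\log|z|^2\,d\mu\ge\kappa$, and $I(\mu)=\infty$ otherwise.

The value $\kappa=0$ gives the Hiai–Petz principle for Haar unitary matrices. The value $\kappa=-\infty$ covers truncations that remove between $1$ and $o(N)$ rows and columns. The matrices $T=\operatorname{diag}(1,\dots,1,e^{\kappa N/2})$ realize every intermediate value.

These rate functions are all different. The uniform measure on the circle of radius $r\le1$ has finite cost exactly when $\log r^2\ge\kappa$. Thus (H2) cannot be omitted from Theorem 1.

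## 10. Proof of Theorem 3

The eigenvalues $s_1>\dots>s_N$ of $X^*X$ have density proportional to
$$\prod_{i<j}(s_i-s_j)^2\prod_ie^{-N\mathcal V(s_i)}.$$
Given $s$, the eigenvalues of $X$ are distributed as those of $U\operatorname{diag}(s)^{1/2}$. Let $L_N$ be their empirical measure, let $\nu_N$ be that of $s$, and put $\kappa_N=N^{-1}\sum_i\log s_i$.

By [HP, Thm. 5.5.1], $\nu_N$ satisfies the LDP in the weak topology with rate $\mathcal E$, and the logarithm of the partition function is $O(N^2)$. Comparing with the partition function for $\mathcal V/2$ gives
$$\mathbb P\Big(\int\mathcal V\,d\nu_N>K\Big)\le e^{-N^2(K/2-C)}.$$
The sets $\{\int\mathcal V\,d\nu\le K\}$ are compact in $\mathcal P_{\log}$. So the LDP for $\nu_N$ holds in $\mathcal P_{\log}$ [DZ, Cor. 4.2.6]. By Weyl's inequality, the pair $(\nu_N,L_N)$ is exponentially tight.

By the contraction principle, it now suffices to prove matching local bounds at each $(\nu,\mu)$, with rate $\mathcal E(\nu)+I_\nu(\mu)$. If $\mathcal E(\nu)=\infty$, this rate is understood to be infinite, and the bounds follow from the LDP for $\nu_N$. So assume $\mathcal E(\nu)<\infty$. Then $\nu$ has no atom at $0$. Write $B_\delta(\cdot)$ for balls in the two spaces.

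**Upper bound.** Every deterministic sequence with $\nu_N\to\nu$ has a subsequence satisfying (H2), and the corresponding rate function is at least $I_\nu$. Theorem 1 and a diagonal argument therefore give
$$\lim_{\delta\to0}\limsup_N\ \sup_{s:\,\nu_N\in B_\delta(\nu)}N^{-2}\log\mathbb P\big(L_N\in B_\delta(\mu)\mid s\big)\le-I_\nu(\mu).$$
Together with the LDP for $\nu_N$, this is the required upper bound.

**Lower bound.** Apply Theorem 1 with $\kappa=-\infty$ in the same way. For every open $G\ni\mu$, it gives
$$\lim_{\delta\to0}\liminf_N\ \inf_{s:\,\nu_N\in B_\delta(\nu),\ \kappa_N\le-\sqrt N}N^{-2}\log\mathbb P(L_N\in G\mid s)\ge-I_\nu(\mu).$$
It remains to show that the restriction on $\kappa_N$ costs nothing at speed $N^2$. We claim that
$$\mathbb P\big(\nu_N\in B_{2\delta}(\nu),\ \kappa_N\le-\sqrt N\big)\ge e^{-O(N^{3/2})}\,\mathbb P\big(\nu_N\in B_\delta(\nu)\big). \tag{18}$$

On the event $\nu_N\in B_\delta(\nu)$, we have $\sum_i\log^+s_i\le CN$, and hence $s_N\le e^C$. The part of this event where $\kappa_N\le-\sqrt N$ is already contained in the event on the left of (18). On the remaining part, $s_N>\eta:=e^{-2N^{3/2}}$ for large $N$.

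On that remaining part, replace $s_N$ by any point of $(0,\eta)$. The Vandermonde factor increases, and the potential factor changes by at most $e^{O(N)}$. The measure $\nu_N$ moves by $o(1)$ in $\mathcal P_{\log}$. The new value of $\kappa_N$ is at most $C-2\sqrt N\le-\sqrt N$.

The old coordinate ranges over a set of length at most $e^C$, and the new one over an interval of length $\eta$. Integrating over the other coordinates proves (18). ∎

## References

- [AB] K. Adhikari, A. Bose, *Limiting spectral distribution of the product of truncated Haar unitary matrices*, arXiv:1807.07240.
- [Ba] Yu. Baryshnikov, *GUEs and queues*, Probab. Theory Related Fields 119 (2001).
- [BD] A. Basak, A. Dembo, *Limiting spectral distribution of sums of unitary and orthogonal matrices*, Electron. Commun. Probab. 18 (2013).
- [BES] Z. Bao, L. Erdős, K. Schnelli, *Local single ring theorem on optimal scale*, arXiv:1612.05920.
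- [BGH] S. Belinschi, A. Guionnet, J. Huang, *Large deviation principles via spherical integrals*, arXiv:2004.07117.
- [Bh] R. Bhatia, *Matrix Analysis*, Springer, 1997.
- [BZ] G. Ben Arous, O. Zeitouni, *Large deviations from the circular law*, ESAIM Probab. Stat. 2 (1998).
- [CGZ] D. Chafaï, N. Gozlan, P.-A. Zitt, *First-order global asymptotics for confined particles with singular pair repulsion*, Ann. Appl. Probab. 24 (2014).
- [Da] J. N. Darroch, *On the distribution of the number of successes in independent trials*, Ann. Math. Statist. 35 (1964).
- [DJL] Z. Dong, T. Jiang, D. Li, *Circular law and arc law for truncation of random unitary matrix*, J. Math. Phys. 53 (2012).
- [DZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
- [FZ] J. Feinberg, A. Zee, *Non-Gaussian non-Hermitian random matrix theory: phase transition and addition formalism*, Nuclear Phys. B 501 (1997).
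- [Ga] D. García-Zelada, *A large deviation principle for empirical measures on Polish spaces: application to singular Gibbs measures*, Ann. Inst. H. Poincaré Probab. Statist. 55 (2019).
- [GKZ] A. Guionnet, M. Krishnapur, O. Zeitouni, *The single ring theorem*, Ann. of Math. 174 (2011).
- [GZ] A. Guionnet, O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002); addendum, 216 (2004).
- [HL] U. Haagerup, F. Larsen, *Brown's spectral distribution measure for R-diagonal elements in finite von Neumann algebras*, J. Funct. Anal. 176 (2000).
- [HP] F. Hiai, D. Petz, *The Semicircle Law, Free Random Variables and Entropy*, AMS, 2000.
- [HS] U. Haagerup, H. Schultz, *Brown measures of unbounded operators affiliated with a finite von Neumann algebra*, Math. Scand. 100 (2007).
- [HZ] C.-W. Ho, P. Zhong, *Deformed single ring theorems*, arXiv:2210.11147.
- [KK] M. Kieburg, H. Kösters, *Exact relation between singular value and eigenvalue statistics*, arXiv:1601.02586.
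- [Me] E. Meckes, M. Meckes, *Spectral measures of powers of random matrices*, Electron. Commun. Probab. 18 (2013).
- [MM] A. Maillard, J.-C. Mourrat, *Efficient computation of the asymptotics of extensive-rank HCIZ integrals*, arXiv:2609.07771.
- [MS] E. Meckes, K. Stewart, *On the eigenvalues of truncations of random unitary matrices*, arXiv:1811.08340; *Eigenvalue rigidity for truncations of random unitary matrices*, arXiv:1905.02233.
- [NS] H. Narayanan, S. Sheffield, *Large deviations for random hives and the spectrum of the sum of two random matrices*, Ann. Probab. 52 (2024).
- [PR] D. Petz, J. Réffy, *Large deviation for the empirical eigenvalue density of truncated Haar unitary matrices*, arXiv:math/0409552.
- [Pr] C. J. Preston, *A generalization of the FKG inequalities*, Comm. Math. Phys. 36 (1974).
- [RV] M. Rudelson, R. Vershynin, *Invertibility of random matrices: unitary and orthogonal perturbations*, arXiv:1206.5180.
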